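\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\newcommand{\nc}{\newcommand}
\nc\on{\operatorname}
\nc\ssec{\subsection}
\nc\sssec{\subsubsection}
\nc{\kk}{\Bbbk}
\nc{\eps}{\varepsilon}
\nc{\Gr}{\on{Gr}_G}
\nc{\Fl}{\on{Fl}_G}
\nc{\Bun}{\on{Bun}}
\nc{\iBun}{{}^\infty\!\on{Bun}_G}
\nc{\IC}{\on{IC}}
\nc{\Av}{\on{Av}}
\nc{\Ad}{\on{Ad}}
\nc{\Hom}{\on{Hom}}
\nc{\End}{\on{End}}
\nc{\Ext}{\on{Ext}}
\nc{\Rep}{\on{Rep}}
\nc{\Res}{\on{Res}}
\nc{\res}{\on{res}}
\nc{\CT}{\on{CT}}
\nc{\slope}{\on{sl}}
\nc{\sD}{\mathsf D}
\nc{\sH}{\mathsf H}
\nc{\Perv}{\mathsf{Perv}}
\nc{\Eig}{\mathsf{Eig}}
\nc{\Hecke}{\mathsf{Hecke}(\Gr,\check G)}
\nc{\cG}{{\check G}}
\nc{\cLambda}{{\check\Lambda}}
\nc{\fg}{\mathfrak g}
\nc{\fm}{\mathfrak m}
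\nc{\fa}{\mathfrak a}
\nc{\BC}{\mathbb C}
\nc{\BZ}{\mathbb Z}
\nc{\BR}{\mathbb R}
\nc{\BG}{\mathbb G}
\nc{\CD}{\mathcal D}
\nc{\CF}{\mathcal F}
\nc{\CG}{\mathcal G}
\nc{\CH}{\mathcal H}
\nc{\CJ}{\mathcal J}
\nc{\CK}{\mathcal K}
\nc{\CL}{\mathcal L}
\nc{\CM}{\mathcal M}
\nc{\CN}{\mathcal N}
\nc{\CO}{\mathcal O}
\nc{\CP}{\mathcal P}
\nc{\CR}{\mathcal R}
\nc{\CS}{\mathcal S}
\nc{\CU}{\mathcal U}
\nc{\CV}{\mathcal V}
\nc{\CW}{\mathcal W}
\nc{\CY}{\mathcal Y}
\nc{\CZ}{\mathcal Z}
\nc{\bT}{\mathbf T}

\begin{document}

\title[Hecke eigensheaves with level structure]{Hecke eigensheaves with level structure\\ and the affine Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a N\'eron--Ogg--Shafarevich criterion for Hecke eigensheaves with arbitrary level structure at a point. Such a sheaf is generated by its spherical averages if and only if its eigenvalue is unramified there. In general, its depth is at most the slope of the eigenvalue. We deduce that, for an irreducible local system on a complete complex curve, the category of all perverse eigensheaves with level structure at a point is equivalent to the category of finitely generated Hecke eigen-sheaves on the affine Grassmannian. This is the local--global compatibility proposed by Arkhipov, Bezrukavnikov, Braverman, Gaitsgory and Mirkovi\'c.
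\end{abstract}


\maketitle

\tableofcontents

\section*{Introduction}

\ssec{Motivation}

Let $G$ be a connected reductive group, $X$ a smooth complete curve and $x$ a point of $X$. Let $\iBun$ be the stack of $G$-bundles with a full level structure at $x$. For a $\cG$-local system $\sigma$ on $X-x$, the Hecke eigensheaves on $\iBun$ with eigenvalue $\sigma$ form a category, on which the loop group $G((t))$ acts. This category replaces the local component at $x$ of an automorphic representation. One therefore expects it to be governed by the restriction of $\sigma$ to the punctured disc.

The paper \cite{ABBGM} opens with a proposal for the first case of this problem, that of an unramified $\sigma$. The eigensheaves should all come from the category $\Hecke$ of Hecke eigen-sheaves on the affine Grassmannian. This is also the unramified case of the local--global conjecture of Frenkel and Gaitsgory \cite{FG}.

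Much is now known about the local side. The Iwahori-monodromic part of $\Hecke$ is described in \cite{ABBGM} through the small quantum group and through semi-infinite flags. The D-module version of the whole category was identified with critical level Kac--Moody modules by Raskin and Yang \cite{RY}. On the global side, the geometric Langlands theorem \cite{GLC} gives, for irreducible $\sigma$, a unique eigensheaf $\CF_\sigma$ without level structure.

\medskip

Convolving $\CF_\sigma$ with perverse sheaves on $\Gr$, we obtain eigensheaves of every level. They are the analogues of oldforms. The substance of the proposal is that there are no newforms. For example, one has to exclude an eigensheaf that is supercuspidal of large depth at $x$ and has an unramified eigenvalue. The results just quoted say nothing about such a sheaf. Nor does the usual comparison by nearby cycles apply, because below parahoric level the Hecke correspondence is not proper over $x$.

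\ssec{The present work}

We prove the proposal of \cite{ABBGM}. For irreducible $\sigma$ and every level, convolution with $\CF_\sigma$ is an equivalence from the finitely generated objects of $\Hecke$ onto the category of all perverse eigensheaves (Theorem \ref{main}). As in \cite{ABBGM}, perverse sheaves here are holonomic D-modules, and irregular singularities are allowed.

The main step is a criterion that holds for every eigenvalue, with any ramification at other points, and also for $\ell$-adic sheaves in characteristic $p\nmid 2|W|$. It does not use \cite{GLC}. A non-zero eigensheaf is generated by its averages under the pro-unipotent Iwahori subgroup, the Iwahori subgroup, or $G[[t]]$ exactly when its eigenvalue is respectively tame, unipotent, or unramified at $x$ (Theorem \ref{NOS}). For a wild eigenvalue we prove that the Moy--Prasad depth is at most the slope (Theorem \ref{depth}). We do not prove the opposite inequality in positive depth.

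\medskip

The new ingredient is a stationary phase computation. Suppose that an eigensheaf transforms under a Moy--Prasad subgroup by a non-nilpotent character. We apply Hecke functors at many points that tend to $x$ at the same rate. The points are arranged so that one modification, near which the computation takes place, moves the level structure only inside this subgroup. On a small ball around that modification the Hecke integral becomes a non-degenerate Gaussian integral. Its critical value has a pole, and this forces the eigenvalue to be wild. No information about the singularities of the eigensheaf is needed.

\medskip

Several ideas are borrowed. Detecting cohomology on a small ball, by comparing its cohomology with and without supports, is the method of special affinoids; see \cite{BW,Mi}, and \cite{Ta} for general groups. Testing a Hecke functor at a cocharacter that centralizes a Higgs field is done in \cite{AGKRRV}, and stationary phase for sheaves goes back to \cite{La}. The d\'evissage of Section 3 is that of Moy and Prasad \cite{MP}, in the categorical form given by Yang \cite{Ya}. Section 4 rests on the central sheaves of \cite{Ga,AB,BFO} and on their relation to cells \cite{Be}. The closest earlier statements concern other objects: depth and slope are compared for Kac--Moody modules in \cite{CK,Ya}, and the ramification of parameters of supercuspidal representations is studied in \cite{GHS}.

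\ssec{Contents}

Section 1 contains the definitions and the three theorems. Section 2 carries out the stationary phase computation. In Section 3 we deduce the bound on the depth. In Section 4 we pass from depth zero to the Iwahori level, and from there to the spherical level. In Section 5 we prove the equivalence. Its delicate point is the comparison of extensions, which we make by a residue computation in the derived Satake category.

\medskip

We work in one of two contexts. In the de Rham context, $\kk=\BC$ and sheaves are holonomic D-modules. In the \'etale context, $\kk$ is algebraically closed of characteristic $p>0$ with $p\nmid 2|W|$, and sheaves are $\overline{\mathbb Q}_\ell$-sheaves. In the first context ``prime to $p$'' is an empty condition, $\BZ_{(p)}$ means $\mathbb Q$, and ``tame'' means regular singular. We write $\sD(\CY)$ for the bounded constructible derived category and $\CL(f)$ for the exponential or Artin--Schreier sheaf of a function $f$. Cohomology sheaves are perverse ones. Tate twists, and shifts that play no role, are omitted.

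We fix $T\subset B\subset G$, with coweight lattice $\cLambda$ and Weyl group $W$. The assumption on $p$ has the following standard consequences.
\begin{itemize}
\item The Lie algebra $\fg$ has a non-degenerate invariant symmetric form $\langle\, ,\rangle$, and centralizers of its elements are smooth.
\item The centralizer of a semi-simple element of $\fg$ is a Levi subgroup $M$, and $\fm$ is the orthogonal sum of its center $\on{Lie}Z(M)$ and $\on{Lie}[M,M]$.
\item The nilpotent cone is cut out by invariants whose degrees divide $|W|$.
\end{itemize}

\section{Background: eigensheaves with level structure}

\ssec{Basic definitions}

\sssec{Level subgroups}

Fix a rational function $t$ on $X$ with a simple zero at $x$. We denote by $G^k\subset G[[t]]$ the congruence subgroups, by $I$ the Iwahori subgroup and by $I^0$ its pro-unipotent radical. A {\it level subgroup} is a closed connected subgroup $K$ of a parahoric that contains some $G^k$. The group $G((t))$ acts on $\iBun$ on the right, and we set $\Bun_K=\iBun/K$.

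In Sections 1--4 bundles may also carry a level structure along a fixed finite subscheme $\Sigma\subset X-x$, which we suppress from the notation. Set $U=X-x-\Sigma$.

For $\eta\in\cLambda\otimes\BR$ and $r\geq 0$, let $K_{\eta,r}\supset K_{\eta,r+}$ be the Moy--Prasad subgroups. Their Lie algebras are spanned by the $\fg_\alpha t^i$ with $\langle\alpha,\eta\rangle+i\geq r$ and $>r$, respectively, where $\alpha$ is a root or $0$. For $s\in\BR/\BZ$ let $\fg(s)$ be the sum of the $\fg_\alpha$ with $\langle\alpha,\eta\rangle\equiv s$. If $r>0$, then $K_{\eta,r}/K_{\eta,r+}$ is the vector group $\fg(r)$. Thus every $\xi\in\fg(-r)$ defines a character sheaf on $K_{\eta,r}$.

\sssec{Eigen-complexes}

For a scheme $Z$ of finite type, let $\sD(Z\times\iBun)$ be the union of the categories $\sD(Z\times\Bun_{G^k})$, $k\geq1$, under the fully faithful pull-back functors. For $V\in\Rep(\cG)$ let $\CV$ be the corresponding spherical perverse sheaf on $\Gr$. Let
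$$\sH_V:\sD(Z\times\iBun)\to\sD(U\times Z\times\iBun)$$
be the Hecke functor, normalized so that the trivial representation gives the pull-back.

Let $\sigma$ be a $\cG$-local system on $U$. An {\it eigen-complex} with eigenvalue $\sigma$ is an object $\CF$ together with isomorphisms
$$\alpha_V:\sH_V(\CF)\simeq V_\sigma\boxtimes\CF,$$
functorial in $V$. We require that $\alpha_V$ be the identity for the trivial representation, and that $\alpha_{V\otimes V'}$ be the restriction to the diagonal of the iterate of $\alpha_V$ and $\alpha_{V'}$. No higher compatibilities are imposed. The same definition applies on $Z\times\Bun_K$, and to complexes that are equivariant against a character sheaf on $K$. When $Z$ is not mentioned, it is a point.

We denote by $\slope(\sigma)$ the largest slope at $x$ of the local systems $V_\sigma$.

\ssec{Generation}

\sssec{}

Consider the following operations on the categories $\sD(Z\times\iBun)$:
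\begin{itemize}
\item $*$-pull-back and $!$-direct image along a map $Z\to Z'$;
\item tensor product with an object of $\sD(Z)$;
\item translation by a family $g:Z\to G((t))$, that is, pull-back under the map $(z,\CP)\mapsto(z,\CP\cdot g(z))$.
\end{itemize}
They commute with the Hecke functors, so they preserve eigen-complexes.

For a collection $\CD$ of objects, let $\CD^\sharp$ consist of the objects obtained from it by finitely many operations. Let $\langle\CD\rangle$ consist of the objects $\CG\in\sD(Z\times\iBun)$, for all $Z$, with the following property: over each quasi-compact open substack of $\Bun_G$, the object $\CG$ lies in the thick subcategory generated by the restrictions of the objects of $\CD^\sharp$ with the same $Z$. A family of translations moves a quasi-compact open substack into another one. Hence $\langle\langle\CD\rangle\rangle=\langle\CD\rangle$.

\sssec{}\label{averages}

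Let $K$ be a level subgroup and $\chi$ a character sheaf on it. Given $\CG$, choose a small pro-unipotent normal level subgroup $K'\subset K$. Let $\Av_{K,\chi}(\CG)$ be the $!$-integral over $K/K'$ of the translates of $\CG$, tensored with $\chi^{-1}$. Up to a shift it does not depend on $K'$. It is a composition of our operations, since $K\to K/K'$ has a section. For trivial $\chi$ we write $\Av_K$.

We say that $\CF$ is {\it generated by its $K$-averages} if $\CF\in\langle\Av_K(\CF^\sharp)\rangle$, and similarly for a set of subgroups. Three remarks will be used repeatedly. Let $\CF$ be an eigen-complex with eigenvalue $\sigma$.

\smallskip

\noindent(a) The objects of $\Av_{K,\chi}(\CF^\sharp)$ are $(K,\chi)$-equivariant eigen-complexes with eigenvalue $\sigma$, and so are their fibers at points of $Z$.

\smallskip

\noindent(b) Hence, if there is no non-zero $(K,\chi)$-equivariant eigen-complex with eigenvalue $\sigma$, then $\Av_{K,\chi}$ annihilates $\langle\CF\rangle$.

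\smallskip

\noindent(c) A $K$-equivariant object is a direct summand of a shift of its $K$-average. So every $K$-equivariant object of $\langle\CF\rangle$ lies in $\langle\Av_K(\CF^\sharp)\rangle$.

\ssec{The results}

\begin{thm}\label{depth}
Let $\CF$ be an eigen-complex on $\iBun$ with eigenvalue $\sigma$, and let $s=\slope(\sigma)$. Then $\CF$ is generated by its averages under the subgroups $K_{\eta,s+}$, $\eta\in\cLambda\otimes\BR$.
\end{thm}

\begin{thm}\label{NOS}
Let $\CF$ be a non-zero eigen-complex on $\iBun$ with eigenvalue $\sigma$. Let $K$ be $I^0$ (resp., $I$, $G[[t]]$). The following are equivalent.

\smallskip

\noindent{\em(1)} At $x$, the local system $\sigma$ is tame (resp., tame with unipotent monodromy, unramified).

\smallskip

\noindent{\em(2)} $\CF$ is generated by its $K$-averages.

\smallskip

\noindent{\em(3)} There is a non-zero eigen-complex on $\Bun_K$ with eigenvalue $\sigma$.
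\end{thm}

\sssec{}

For the third theorem we take the de Rham context and $\Sigma=\emptyset$. Let $\sigma$ be a local system on the complete curve $X$ that is irreducible, i.e., has no reduction to a proper parabolic. Fix a trivialization of its fiber at $x$.

Let $K\subset G[[t]]$ be a pro-unipotent level subgroup, for example $G^k$ with $k\geq 1$. Let $\Eig_\sigma^K$ be the category of perverse sheaves on $\Bun_K$ with the structure of an eigen-complex with eigenvalue $\sigma|_U$. Morphisms are required to commute with the $\alpha_V$.

Let $\CR$ be the spherical ind-perverse sheaf corresponding to the algebra of functions on $\cG$. The category $\Hecke^K$ of \cite[Sect.~1.3]{ABBGM} is the category of right $\CR$-modules in the ind-completion of $\Perv(\Gr)^K$. We call the modules $\CS\star\CR$, $\CS\in\Perv(\Gr)^K$, {\it free}, and their quotients {\it finitely generated}.

\begin{thm}\label{main}
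The category $\Eig_\sigma^K$ is abelian, and there is an equivalence
$$\Phi:\Hecke^K_{f.g.}\to\Eig_\sigma^K,\qquad \Phi(\CS\star\CR)=\CS\star\CF_\sigma.$$
These equivalences are compatible with the change of $K$ and, on the union over all $K$, with translations by $G((t))$.
\end{thm}

Combining the case $K=I^0$ with the description of $\Hecke^{I^0}$ in \cite[Sects.~1.2 and 1.3]{ABBGM}, we obtain:

\begin{cor}
Let $G$ have connected center, and let $\ell$ be a sufficiently large even integer as in \cite[Sect.~1.1]{ABBGM}. Then $\Eig_\sigma^{I^0}$ is equivalent to the regular block $\mathfrak u_\ell\text{-}\on{mod}_0$ of the small quantum group.
\end{cor}

\section{A stationary phase computation}

\ssec{Non-nilpotent characters}

In this section we prove the following.

\begin{thm}\label{wild}
Let $\eta\in\cLambda\otimes\BZ_{(p)}$, let $r\in\BZ_{(p)}$ be positive, and let $\xi\in\fg(-r)$ be non-nilpotent. If there is a non-zero $(K_{\eta,r},\xi)$-equivariant eigen-complex $\CF$ with eigenvalue $\sigma$, then $\slope(\sigma)\geq r$.
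\end{thm}

\sssec{}

Write $\eta=\nu/e$ and $r=m/e$, where $\nu\in\cLambda$, the positive integer $e$ is prime to $p$, and $m=2h$ is even. We will show that
\begin{equation}\label{goal}
e\cdot\slope(\sigma)\geq m-1.
\end{equation}
This suffices, since $(e,\nu,m)$ can be multiplied by any positive integer prime to $p$.

Set $v=t^{1/e}$. Conjugation by $\nu(v)$ identifies $G((t))$ with the group of {\it equivariant} elements of $G((v))$, i.e., those satisfying
$$g(\zeta v)=\nu(\zeta)\,g(v)\,\nu(\zeta)^{-1},\qquad\zeta\in\mu_e.$$
For $n\geq1$, the subgroup $K_n:=K_{\eta,n/e}$ consists of the equivariant elements congruent to $1$ modulo $v^n$. Write $\fg_n=\fg(n/e)$.

\sssec{}

Let $M$ be the centralizer of the semi-simple part of $\xi$, and let $S$ be the connected center of $M$. Both are normalized by $\nu(\mu_e)$. Decompose $\fg$ under $S$:
$$\fg=\fm\oplus\bigoplus_{\alpha\neq0}\fg^\alpha.$$
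The operator $\on{ad}\xi$ is invertible on each $\fg^\alpha$, $\alpha\neq 0$. The semi-simple part of $\xi$ is a non-zero element of $\on{Lie}S$, so $S$ has a cocharacter $\lambda$ with $\langle\xi,d\lambda\rangle\neq0$.

Set $H=K_{h+1}$. The quotient $H/K_{m+1}$ is a vector group, whose dual consists of the collections $\phi=(\phi_n\in\fg_{-n})_{h<n\leq m}$. By Fourier inversion, $\Av_{H,\phi}(\CF)\neq0$ for some $\phi$, and necessarily $\phi_m=\xi$.

Conjugation by an element of $K_j$ with leading term $a\in\fg_j$ changes $\phi_{m-j}$ by $\pm[a,\xi]$, and does not change $\phi_n$ for $n>m-j$. We apply this for $j=1,2,\dots$ to remove the components of the $\phi_n$ outside $\fm$. Thus we may assume that
$$\CF\text{ is }(H,\phi)\text{-equivariant},\qquad\phi_m=\xi,\qquad\phi_n\in\fm\text{ for all }n.$$

\ssec{A space of rational loops}

\sssec{}

Choose $d>2m$ prime to $e$ and to $p$. For a general $c_0\in\kk^\times$, the $2d$ roots of $1+u^d$ and $1+c_0u^m+u^d$ have pairwise distinct $e$-th powers. Indeed, for two roots of the same polynomial this is an open condition that holds at $c_0=0$, and a given non-zero number is a root of the second polynomial for only one $c_0$.

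Set $c=c_0+\eps$. Let $C$ be an affine \'etale neighborhood of $0$ in the $\eps$-line on which the roots $u_1,\dots,u_{2d}$ of $1+u^d$ and $1+cu^m+u^d$ are regular functions. We shrink $C$ freely, and write $C^\circ=C-0$. The points $\zeta u_i\in\mathbb P^1$, $\zeta\in\mu_e$, will be called {\it marked}. Define an equivariant rational map $g_0:\mathbb P^1\dashrightarrow S$, depending on a point of $C$, by
$$g_0(u)=\prod_{\zeta\in\mu_e}\nu(\zeta)^{-1}\,\lambda\Bigl(1+\frac{c\,(\zeta u)^m}{1+(\zeta u)^d}\Bigr)\,\nu(\zeta).$$
It is regular away from the marked points, and $g_0\equiv1$ modulo $u^{-m-1}$ at infinity. At zero, $g_0\equiv1+su^m$ modulo $u^{m+1}$, where
$$\kappa:=\langle\xi,s\rangle=e\,\langle\xi,d\lambda\rangle\,(c_0+\eps).$$
It follows that
\begin{equation}\label{slope of L}
\text{the slope of }\CL(\kappa\eps^{-m})\text{ at }\eps=0\text{ is }m\text{ or }m-1.
\end{equation}
The second case occurs when $p$ divides $m$. It is for this case that $c$ was made to depend on $\eps$.

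\sssec{}

Let $Y$ be the scheme over $C$ that classifies equivariant maps $g$ from the complement of the marked points in $\mathbb P^1$ to $G$, subject to two conditions. First, $g(\infty)=1$. Second, in the affine Grassmannian at each $u_i$, the point $g^{-1}$ lies in the $G[[u-u_i]]$-orbit of $g_0^{-1}$.

A point of the product of these $2d$ orbits defines an equivariant modification of the trivial bundle on $\mathbb P^1$. The modified bundle is trivial over an open subset, and there it has a unique trivialization normalized at infinity. Hence $Y$ is open in the product of the orbits. In particular, $Y$ is smooth over $C$.

\sssec{}

At $\eps=0$ write $\alpha(g_0)=a_\alpha/b_\alpha$, where $a_\alpha$ and $b_\alpha$ are coprime monic polynomials of the same degree $d_\alpha$. They do not vanish at $0$, and $a_\alpha=b_{-\alpha}$. The behavior of $g_0$ at zero and infinity gives
\begin{equation}\label{a-b}
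u^m\mid b_\alpha-a_\alpha,\qquad\deg(b_\alpha-a_\alpha)<d_\alpha-m.
\end{equation}
We write a tangent vector to the fiber of $Y$ over $\eps=0$, at $g_0$, as $\theta=\delta g\cdot g_0^{-1}$. The tangent space $\bT$ is then the space of equivariant vectors in
$$\widetilde\bT=\bigoplus_{\alpha\neq0}\fg^\alpha\otimes\{f/b_\alpha\ :\ f\in\kk[u],\ \deg f<d_\alpha\}.$$
We denote by $\theta^\alpha$ the components of $\theta$. A lower index, as in $\theta_n$, will denote a Taylor coefficient at $u=0$.

\sssec{}

Replace $Y$ by an affine neighborhood of the section $g_0$ that has \'etale coordinates $w_j$ over $C$ cutting out this section. Define
$$R=\CO(Y)[w_j/\eps^h],\qquad\CU=\on{Spec}R.$$
One should think of $\CU$ as the ball of radius $|\eps|^h$ around $g_0$. It is smooth over $C$, it coincides with $Y$ over $C^\circ$, and its fiber over $0$ is the vector space $\bT$. The universal map $g$ over $\CU$ satisfies $gg_0^{-1}\equiv1+\eps^h\theta$ modulo $\eps^{h+1}$, where $\theta$ is the tautological vector.

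\ssec{The phase function}

Consider the following quadratic form on $\widetilde\bT$. It is invariant under $\mu_e$.
\begin{equation}\label{Q}
Q(\theta)=-\frac12\sum_{\alpha\neq0}\Res_{b_\alpha=0}\,\langle\xi,[\theta^{-\alpha},\theta^\alpha]\rangle\frac{du}{u^{m+1}}
-\frac12\sum_{0\leq n<h}\langle\xi,[\theta_n,\theta_{m-n}]\rangle.
\end{equation}

\begin{prop}\label{phase}
In the group $G(R[\eps^{-1}][v]/v^{m+1})$ there is a factorization $g(v/\eps)=\tau_0\tau_1$ into equivariant elements with the following properties.

\smallskip

\noindent{\em(1)} $\tau_0\in G(R[v]/v^{m+1})$, and $\tau_0\equiv\exp(\theta_hv^h)$ modulo $\eps$.

\smallskip

\noindent{\em(2)} $\tau_1\in H/K_{m+1}$, and $\phi(\tau_1)=\kappa\eps^{-m}+q$, where $q\in R$ and $q\equiv Q(\theta)$ modulo $\eps$.
\end{prop}

Here is the meaning of $\exp$. Let $\fa$ be an ideal of a $\kk$-algebra $A$ with $\fa^3=0$. Since $2$ is invertible, there is a bijection $\exp$ from $\fg\otimes\fa$ to the kernel of $G(A)\to G(A/\fa)$. It is functorial in $(A,\fa)$, commutes with conjugation, and satisfies $\exp(a)\exp(b)=\exp(a+b+\frac12[a,b])$.

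\begin{proof}
\noindent{\bf Step 1.} We work modulo $\eps^{m+1}$, with $\fa=(\eps^h)$. Note that $\fa^3=0$ and $\fa^2=(\eps^m)$. Write $g=\exp(\Xi)g_0$. The function $\Xi$ is regular away from the marked points, vanishes at infinity, and is congruent to $\eps^h\theta$ modulo $\eps^{h+1}$. Let us compute its $\fm$-component $\Xi^0$.

Near a marked point we can write $g=\exp(A)g_0\exp(-A')$, where $A$ and $A'$ are regular and have coefficients in $\fa$. Therefore
$$\Xi=A-\Ad_{g_0}A'+\tfrac12[A,\Xi].$$
As $g_0$ centralizes $\fm$, the polar part of $\Xi^0$ equals that of $\frac12\sum_\alpha[A^{-\alpha},\Xi^\alpha]$.

Modulo $\fa^2$ we have $\Xi^\alpha=A^\alpha-\alpha(g_0)A'^\alpha$. So only those $\alpha$ contribute for which $\alpha(g_0)$ has a pole at our point. For such $\alpha$, the difference $A^{-\alpha}-\Xi^{-\alpha}=\alpha(g_0)^{-1}A'^{-\alpha}$ has a regular bracket with $\Xi^\alpha$. Thus the polar part of $\Xi^0$ equals that of $\frac12\eps^m\sum[\theta^{-\alpha},\theta^\alpha]$, where the sum is over these $\alpha$.

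The function $\Xi^0$ is the sum of its polar parts. Hence it is divisible by $\eps^m$. By the residue theorem, $\langle\xi,\Xi_m\rangle$ is $\eps^m$ times the first term of \eqref{Q}.

\smallskip

\noindent{\bf Step 2.} Put $v=\eps u$. Then
$$R'=R[v]/v^{m+1}=\bigoplus_{n\leq m}\eps^nR\,u^n$$
is a subring of $R[u]/u^{m+1}$, and it contains the ideal generated by $\eps^m$. Let $J_1$ and $J_2$ be the intersections of $R'$ with the ideals $(\eps^{m+1})$ and $(u^{h+1})$ of $R[u]/u^{m+1}$.

Set $\Xi'=\sum_{n\leq h}\Xi_nu^n$. Since $\Xi$ is divisible by $\eps^h$, the element $\exp(\Xi')$ lies in $G(R'/J_1)$. Since $g\equiv1$ modulo $(\eps^h,u^{h+1})$, the reduction of $g$ modulo $u^{h+1}$ lies in $G(R'/J_2)$. These two elements agree modulo $J_1+J_2$. The ideal $J_1\cap J_2$ has square zero, so they have a common lift $\tau_0\in G(R')$. We can choose it to be equivariant, because $e$ is invertible. For $n<h$ the term $\Xi_nu^n$ lies in $\eps R'$, which gives (1).

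\smallskip

\noindent{\bf Step 3.} The element $\tau_1=\tau_0^{-1}g$ is congruent to $1$ modulo $u^{h+1}$. Write it additively as $\sum_{h<n\leq m}\gamma_nu^n$, with $\gamma_n\in\fg\otimes R$. Modulo $\eps^{m+1}$ we have
$$\sum\gamma_nu^n=(\Xi-\Xi')-\tfrac12[\Xi',\Xi-\Xi']+su^m.$$
Now $\phi(\tau_1)=\sum\eps^{-n}\langle\phi_n,\gamma_n\rangle$, and only the $\fm$-components of the $\gamma_n$ enter. For $n<m$ they are divisible by $\eps^m$, by Step 1, so these terms lie in $\eps R$. The term with $n=m$ is $\kappa\eps^{-m}+Q(\theta)$ modulo $\eps R$.
\end{proof}

\begin{prop}\label{Gauss}
Let $\varpi:\bT\to\fg_h$ be the map $\theta\mapsto\theta_h$. Then the map $\varpi_!\CL(Q)\to\varpi_*\CL(Q)$ is an isomorphism, and both sides are a shift of the rank one skyscraper at $0$.
\end{prop}

\begin{proof}
We will show that $Q$ is non-degenerate, and that the linear forms factoring through $\varpi$ span an isotropic subspace for the dual form. Granting this, there are coordinates $(z_i,z'_i,z''_j)$ such that $Q=\sum z_iz_i'+\sum(z_j'')^2$, and such that $\varpi$ is the projection to the $z_i$ followed by a linear embedding. The assertion is then the computation of a Gauss sum and of the Fourier transform of the constant sheaf. In both, the $!$- and $*$-integrals agree \cite{La}.

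As $e$ is invertible, it is enough to check the two properties on $\widetilde\bT$. This space is the orthogonal sum of the contributions of the pairs $\pm\alpha$. Fix a pair and drop the index $\alpha$ from $a_\alpha$ and $b_\alpha$. By the residue theorem, the contribution of the pair to $Q$ is the tensor product of the perfect pairing $\langle\xi,[\ ,\ ]\rangle$ on $\fg^{-\alpha}\times\fg^\alpha$ with a pairing of the form
$$\beta(f',f)=\Res_{a=0}\frac{f'f}{ab}\frac{du}{u^{m+1}}+\sum_{n=0}^mc'_n\,(f'/a)_n\,(f/b)_{m-n}$$
on polynomials of degree $<d_\alpha$. The values of the constants $c'_n$ do not matter. The first term, which we call $\beta_0$, is a perfect pairing on $\kk[u]/(a)$.

For $0\leq n\leq m$ set $f^{(n)}=u^{m-n}(a-b)$. By \eqref{a-b}, this polynomial has degree $<d_\alpha$ and is divisible by $u^{2m-n}$. Moreover,
$$\beta_0(f',f^{(n)})=\Res_{a=0}\Bigl(\frac{f'}b-\frac{f'}a\Bigr)\frac{du}{u^{n+1}}=(f'/a)_n.$$
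Hence $\beta(f',f)=\beta_0(f',(1+D)f)$, where $Df=\sum c'_n(f/b)_{m-n}f^{(n)}$. If $u^j$ divides $f$, then $u^{m+j}$ divides $Df$. So $D$ is nilpotent, and $\beta$ is perfect.

Finally, the vector that is $\beta$-dual to the form $f'\mapsto(f'/a)_h$ is $(1+D)^{-1}f^{(h)}$. It is divisible by $u^{m+h}$, so it is annihilated by $f\mapsto(f/b)_h$. This is the required isotropy.
\end{proof}

\ssec{Proof of Theorem \ref{wild}}

\sssec{}

We regard $\CF$ as a complex on $\CY=\Bun_{K_{m+1}}$. By \cite[Theorem 2]{DS}, a family of $G$-bundles on $X$ becomes Zariski locally trivial after an \'etale base change. So we can find a scheme $Z$, a bundle $\CP$ on $Z\times X$, and a trivialization $\beta$ of $\CP$ on a Zariski neighborhood of $Z\times x$, such that the resulting map $Z\to\CY$ is smooth and $\CF_Z:=\CF|_Z$ is non-zero.

Since $t$ is \'etale at $x$, after replacing $C$ we have maps $y_i:C\to X$ with $y_i(0)=x$ and $t(y_i)=(\eps u_i)^e$. Over $C^\circ$ they are distinct points of $U$. From now on we work over a sufficiently small neighborhood of $Z\times0$ in $Z\times C$, and do not record this in the notation.

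\sssec{}

The element
$$\hat g=\nu(v)^{-1}g(v/\eps)\,\nu(v)$$
is invariant under $\mu_e$, so it is a function of $t$. It is regular on a neighborhood of the divisor $x+\sum y_i$ in $\CU\times X$, with this divisor removed. For $\eps=0$ it equals $1$, since $g(\infty)=1$.

Modify $\CP$ along $x+\sum y_i$ by declaring $\beta\hat g^{-1}$ to be a trivialization near this divisor. We get a map $\CP':\CU\times Z\to\iBun$, which for $\eps=0$ is given by $(\CP,\beta)$. Set
$$\rho=\CP'\cdot\tau_0:\CU\times Z\to\CY.$$
For $\eps=0$ this is the smooth map $(\theta,z)\mapsto z\cdot\exp(\theta_hv^h)$. Therefore $\CU\times Z\to\CY\times C$ is smooth near $\eps=0$.

Let $\pi:\CU\times Z\to C\times Z$ be the projection, and set
$$\CG=\rho^*\CF\otimes\CL(q).$$
We write $i$ and $j$ for the embeddings of the loci $\eps=0$ and $\eps\neq0$.

\sssec{}

Over $C^\circ$, the point $\CP'\cdot\tau_0\tau_1$ of $\CY$ has the original level structure $\beta$ at $x$. So it is the Hecke modification of $(\CP,\beta)$ at the points $y_i$ with position $g^{-1}$. Thus $\CU\times Z$ is, over $C^\circ$, an open subset of the smooth locus of the support of a Hecke kernel. This kernel is attached to irreducible representations $V_i$ placed at the $y_i$, and its support is proper over $C^\circ\times Z$.

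By the equivariance of $\CF$ and Proposition \ref{phase}, the integrand of the Hecke functor on our open subset is $\CG\otimes\CL(\kappa\eps^{-m})$. By the Hecke property, the map $j^*\pi_!\CG\to j^*\pi_*\CG$ therefore factors through a shift of
$$E'\boxtimes\CF_Z,\qquad\text{where}\quad E'=E\otimes\CL(-\kappa\eps^{-m}),\quad E=\bigotimes_iy_i^*(V_i)_\sigma.$$

\sssec{}

Let $\pi_0$ and $\CG_0$ be the restrictions of $\pi$ and $\CG$ to $\eps=0$. Consider the composition
\begin{equation}\label{composite}
\pi_{0!}\CG_0\to\pi_{0*}\CG_0\to\pi_{0*}i^*j_*j^*\CG.
\end{equation}
We claim that it is non-zero. The second arrow is a split injection, because near $\eps=0$ the complex $\CG$ is a smooth pull-back of $\CF\boxtimes\on{const}_C$ tensored with a local system.

To study the first arrow, factor $\pi_0$ through $\varpi\times\on{id}:\bT\times Z\to\fg_h\times Z$. The map
$$\fg_h\times Z\to\fg_h\times\CY,\qquad(a,z)\mapsto(a,z\cdot\exp(av^h))$$
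is smooth. By smooth base change, the two direct images of $\CG_0$ on $\fg_h\times Z$ are the pull-backs of $\varpi_!\CL(Q)\boxtimes\CF$ and $\varpi_*\CL(Q)\boxtimes\CF$. By Proposition \ref{Gauss} they coincide and are supported on $0\times Z$. So the first arrow is an isomorphism between shifts of $\CF_Z\neq 0$. The claim follows.

On the other hand, $\pi_{0!}\CG_0=i^*\pi_!\CG$, and \eqref{composite} equals the composition
$$i^*\pi_!\CG\to i^*j_*j^*\pi_!\CG\to i^*j_*j^*\pi_*\CG\to\pi_{0*}i^*j_*j^*\CG.$$
The middle arrow factors through a shift of $(i^*j_*E')\otimes\CF_Z$. Hence $i^*j_*E'\neq0$, and $0$ is one of the slopes of $E'$. By \eqref{slope of L}, $E$ has a slope $\geq m-1$. But each $y_i$ is tamely ramified of index $e$, so the slopes of $E$ are at most $e\cdot\slope(\sigma)$. This proves \eqref{goal}.\qed

\section{Lowering the depth}

\ssec{Proof of Theorem \ref{depth}}

We follow \cite{MP} and \cite[Sect.~3]{Ya}. Let $\CF$ be an eigen-complex with eigenvalue $\sigma$.

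\begin{prop}\label{descent}
Let $r>\slope(\sigma)$, and let $\CG\in\langle\CF\rangle$ be $K_{\eta,r+}$-equivariant. Then $\CG\in\langle\CD\rangle$, where $\CD$ consists of the objects of $\langle\CF\rangle$ that are $K_{\eta',r}$-equivariant for some $\eta'$.
\end{prop}

\begin{proof}
\noindent{\bf Step 1.} We show that $\Av_{K_{\eta,r},\xi}(\CG)=0$ for every non-nilpotent $\xi\in\fg(-r)$. Some invariant polynomial of degree $n$ dividing $|W|$ is non-zero on $\xi$. Its monomials have $T$-weight zero, so $nr\in\BZ$. Thus $r\in\BZ_{(p)}$.

The roots $\alpha$ with $\langle\alpha,\eta\rangle\in\BZ_{(p)}$ form a root subsystem. The torsion in the quotient of the weight lattice by their span is annihilated by the order of its Weyl group, so it is prime to $p$. We can therefore move $\eta$ slightly into $\cLambda\otimes\BZ_{(p)}$, keeping the values of these roots. This changes neither $K_{\eta,r}$ nor $K_{\eta,r+}$. Now apply Theorem \ref{wild} and Sect.~\ref{averages}(b).

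\smallskip

\noindent{\bf Step 2.} Let $L\supset T$ be the Levi subgroup of $K_{\eta,0}$; its Lie algebra is $\fg(0)$. For $\gamma\in\cLambda$ let $\fg(-r)_\gamma$ be the sum of the weight spaces of $\fg(-r)$ that are positive on $\gamma$. If $\eta'=\eta+\delta\gamma$ with $\delta>0$ small, then $K_{\eta,r+}\subset K_{\eta',r}\subset K_{\eta,r}$, and $\fg(-r)_\gamma$ is the annihilator of $K_{\eta',r}$.

The nilpotent locus $N\subset\fg(-r)$ is the union of the finitely many sets $L\cdot\fg(-r)_\gamma$. We recall the reason. Centralizers are smooth and $[\fg,\xi]\cap\fg(-r)=[\fg(0),\xi]$, so the $L$-orbits in $G\xi\cap\fg(-r)$ are open. For nilpotent $\xi$ it follows that $\kk^\times\xi\subset L\xi$, and the Hilbert--Mumford criterion applies.

\smallskip

\noindent{\bf Step 3.} The objects $\Av_{K_{\eta,r},\xi}(\CG)$ form a family $\hat\CG\in\langle\CF\rangle$ parametrized by $\fg(-r)\times Z$. By Fourier inversion, $\CG$ is a shift of its $!$-integral over $\fg(-r)$. By Step 1, the family is supported on $N$.

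By Step 2 and Noetherian induction, $N$ has a stratification with the following property. Each stratum has a finite flat cover $N'$, with a map $N'\to L$ that moves the tautological vector into some $\fg(-r)_\gamma$. The translate of $\hat\CG|_{N'}$ by this map is $K_{\eta',r}$-equivariant, so it belongs to $\CD$. The restriction of $\hat\CG$ to the stratum is a direct summand of the direct image of $\hat\CG|_{N'}$. Hence $\hat\CG$, and with it $\CG$, lies in $\langle\CD\rangle$.
\end{proof}

\sssec{}

For a subgroup $K$ of the form $K_{\eta,r+}$, let $r(K)$ be the least $r'\geq\slope(\sigma)$ such that $K\supset K_{\eta',r'+}$ for some $\eta'$. The minimum exists, since the condition is given by finitely many non-strict linear inequalities. Up to conjugation by $\cLambda$, there are only finitely many subgroups $K_{\eta,r+}$ with $r$ below a given bound. So $r(K)$ takes finitely many values on them.

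Each $K_{\eta',r}$ with $r>0$ equals $K_{\eta',r'+}$ for some $r'<r$. Thus Proposition \ref{descent} lowers $r(K)$ as long as $r(K)>\slope(\sigma)$. Starting from $\CF$, we reach $r(K)=\slope(\sigma)$ in finitely many steps. By Sect.~\ref{averages}(c), this proves Theorem \ref{depth}.\qed

\ssec{The tame case}

\begin{cor}\label{tame}
If $\sigma$ is tame at $x$, then $\CF$ is generated by its $I^0$-averages.
\end{cor}

\begin{proof}
By Theorem \ref{depth}, it is enough to treat a $K_{\eta,0+}$-equivariant $\CG\in\langle\CF\rangle$. After a translation we may assume that $K_{\eta,0+}\subset I^0\subset K_{\eta,0}$. The skyscraper at the unit of $L=K_{\eta,0}/K_{\eta,0+}$ is a direct summand of the Springer sheaf. Hence $\CG$ is a summand of a shift of the integral, over the flag variety of $L$, of the family $l\cdot\Av_{I^0}(l^{-1}\cdot\CG)$. It remains to cut the flag variety into Bruhat cells, each of which lifts to $L$.
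\end{proof}

\section{The Iwahori case}

\ssec{Central sheaves}

\sssec{}\label{central}

Let $\chi$ be a Kummer local system on $T$, of any order. We view it as a character sheaf on $I$. The complexes on $G((t))$ that are $(I,\chi)$-equivariant on both sides form a monoidal category, whose unit we denote by $\delta$.

The Hecke stack of $\Bun_I$ extends over $x$ and remains ind-proper. It is modeled on a family over $X$ with fibers $\Gr$ away from $x$ and $\Fl$ at $x$. The level $I^0$ defines a $T$-torsor $\widetilde{\on{Fl}}_X$ over this family, trivialized away from $x$. Let $\Psi$ denote tame nearby cycles at $x$, and set $\CZ_V=\Psi(\CV\boxtimes\chi)$. By equivariance under loop rotation, these are the full nearby cycles; see \cite[Sect.~5.2]{AB}. We need two properties of this construction.

\smallskip

\noindent(Z1) The functor $V\mapsto\CZ_V$ is monoidal.

\smallskip

\noindent(Z2) For an $(I,\chi)$-equivariant $\CG\in\sD(Z\times\iBun)$ there is an isomorphism $\Psi(\sH_V\CG)\simeq\CZ_V\star\CG$, compatible with the monodromy.

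\smallskip

Both are obtained by the argument of \cite{Ga}; see also \cite[Sect.~2]{BFO}. Namely, each convolution is a proper direct image of a complex that is smooth-locally an external product, and nearby cycles commute with these operations. If $\CG$ is an eigen-complex, (Z2) gives an isomorphism, compatible with the monodromy,
\begin{equation}\label{Z on eigen}
\CZ_V\star\CG\simeq\Psi(V_\sigma)\otimes\CG.
\end{equation}

\begin{lem}\label{trace}
Let $\CZ'_V$ be the direct summand of $\CZ_V$ on which the monodromy has no eigenvalue $1$. If $\chi$ is non-trivial and $V$ is faithful, then $\delta$ is a direct summand of $\CZ_{V^*}\star\CZ'_V$.
\end{lem}

For $\chi$ of finite order this can be read off from \cite[Sect.~2]{BFO}. The following argument covers all $\chi$.

\begin{proof}
Let $\mathsf e$ be the projector onto $\CZ'_V$. We compute the scalar
$$\delta\to\CZ_{V^*}\star\CZ_V\xrightarrow{1\star\mathsf e}\CZ_{V^*}\star\CZ_V\to\delta,$$
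where the outer arrows come from (Z1).

Let $\BG_m$ act on $\widetilde{\on{Fl}}_X$ by conjugation through a regular cocharacter. The fixed locus is the analogous family for the group $T$. It is a disjoint union of $T$-torsors over $X$, indexed by $\mu\in\cLambda$. Hyperbolic localization $\CT$ commutes with nearby cycles \cite{Ri}. By \cite{MV}, the $\mu$-component of $\CT(\CZ_V)$ is therefore a shift of $V(\mu)\otimes\chi$. The trivialization of the $\mu$-th torsor away from $x$ differs from a regular one by $t^{\pm\mu}$. So $\mathsf e$ acts on this component by $0$ if $\mu^*\chi$ is trivial, and by $1$ otherwise.

In the same way, $\CT(\CZ_{V^*}\star\CZ_V)$ is given by $V^*\otimes V$. We can compute it on the convolution space, either by attractors or by repellers. This gives two filtrations. They are the nearby cycles of the corresponding filtrations away from $x$, which are the increasing and the decreasing filtration by the weight in the factor $V$. The endomorphism $1\star\mathsf e$ is defined on the convolution space, so it preserves both. Hence it preserves each $V^*\otimes V(\mu)$, and acts there by $0$ or $1$ as above.

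Our scalar is thus the sum of $\dim V(\mu)$ over the $\mu$ with $\mu^*\chi$ non-trivial. It is non-zero, since the weights of $V$ generate $\cLambda$.
\end{proof}

\ssec{Unipotent monodromy}

\begin{lem}\label{Mellin}
Let $\CG$ be a complex on a $T$-torsor over a stack of finite type.

\smallskip

\noindent{\em(1)} If $\Av_{T,\chi}(\CG)=0$ for all $\chi$, then $\CG=0$.

\smallskip

\noindent{\em(2)} If $\Av_{T,\chi}(\CG)=0$ for all non-trivial $\chi$, then $\CG$ lies in the thick subcategory generated by $\Av_T(\CG)$.
\end{lem}

\begin{proof}
Induction on the rank reduces both assertions to $T=\BG_m$.

Suppose first that the base is a point. For general $\chi$, the twisted cohomology of each perverse constituent of $\CG$ lives in degree $0$. So all constituents have Euler characteristic $0$. An irreducible perverse sheaf on $\BG_m$ with Euler characteristic $0$ is a Kummer local system; see \cite{Ka}. Thus $\CG$ is the direct sum of its generalized $\chi$-eigenparts, and $\Av_{T,\chi}$ detects the $\chi$-part. This proves (1) over any base. It also shows that, under the assumption of (2), $\CG$ has unipotent lisse cohomology on each fiber.

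We claim that all constituents of $\CG$ are then pull-backs from the base. To check this we may take the base to be a scheme, equal to the closure of the image of the support. Over a dense open subset, restriction to the fibers is t-exact up to a shift on the constituents, and commutes with their direct images. There each constituent has a non-zero direct image in degree $-1$, so it is a pull-back by \cite[4.2.6]{BBD}. The restriction of $\CG$ over the complement satisfies the same assumption, and Noetherian induction proves the claim.

Finally, let $\CL_n$ be the unipotent Jordan block of rank $n$ on $\BG_m$, with the surjections $\CL_{n+1}\to\CL_n$. Compatible generators of the stalks at $1$ give maps from $\CG$ to the $!$-convolutions $\CL_n[2]\star\CG$. Their cones form an essentially zero projective system. This is clear for a pull-back, and it follows for $\CG$ by the claim. So for large $n$ the complex $\CG$ is a direct summand of $\CL_n[2]\star\CG$, which is an iterated extension of shifts of $\Av_T(\CG)$.
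\end{proof}

\begin{cor}\label{unipotent}
If $\sigma$ is tame at $x$ with unipotent monodromy, then $\CF$ is generated by its $I$-averages.
\end{cor}

\begin{proof}
By \eqref{Z on eigen}, $\CZ'_V$ annihilates every $(I,\chi)$-equivariant eigen-complex with eigenvalue $\sigma$. If $\chi$ is non-trivial, such a complex is zero by Lemma \ref{trace}. By Sect.~\ref{averages}(b), Lemma \ref{Mellin}(2) then applies to every $I^0$-equivariant object of $\langle\CF\rangle$, over any quasi-compact open substack. We conclude by Corollary \ref{tame}.
\end{proof}

\ssec{Trivial monodromy}

\sssec{}

Now let $\chi$ be trivial, so that $\CZ_V\in\Perv(\Fl)^I$. The monodromy of $\CZ_V$ is unipotent \cite{Ga}; let $N_V$ be its logarithm. We recall two more properties.

\smallskip

\noindent(Z3) For $L\in\Perv(\Fl)^I$, the object $\CZ_V\star L$ is the sheaf of nearby cycles of $\CV\boxtimes L$ in a degeneration of $\Gr\times\Fl$ to $\Fl$, and $N_V\star L$ is the logarithm of its monodromy. In particular, convolution with $\CZ_V$ is exact. See \cite{Ga}.

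\smallskip

\noindent(Z4) Let $\CO$ be the algebra of functions on $\check\fg$. There is an additive monoidal functor $\CZ$ on the category of $\cG$-equivariant $\CO$-modules of the form $V\otimes\CO$. It sends $V\otimes\CO$ to $\CZ_V$, and the tautological endomorphism of $V\otimes\CO$ to $N_V$. See \cite[Sect.~3]{AB} and \cite{AR}.

\smallskip

By means of free resolutions, $\CZ$ extends to a triangulated functor $D^b\on{Coh}^\cG(\check\fg)\to\sD(\Fl)^I$.

\sssec{}

Let $\CJ\subset\sD(\Fl)^I$ be the thick two-sided ideal generated by the constant sheaf $\IC_{w_0}$ on $G[[t]]/I$. By the decomposition theorem, $\CJ$ is generated as a thick subcategory by irreducible perverse sheaves. So an object lies in $\CJ$ if and only if all its constituents do.

The next lemma is a special case of the relation between cells and nilpotent orbits \cite{Be}. We include a direct proof.

\begin{lem}\label{cell}
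If $L=\IC_w$ satisfies $N_V\star L=0$ for all $V$, then $L\in\CJ$.
\end{lem}

\begin{proof}
For the coweights $\lambda$ of a suitable Weyl chamber we have $l(\lambda w)=l(\lambda)+l(w)$. Take a regular $\mu$ in this chamber, and let $\lambda=2\mu$. In the affine Weyl group write $\mu=v\mu_0v^{-1}$, where $v\in W$ and $l(\mu_0w_0)=l(\mu_0)-l(w_0)$. Then $l(v\mu_0w_0)\leq l(v)+l(\mu)-l(w_0)$ and $l(\mu_0v^{-1})\leq l(\mu)-l(v)$. Therefore the lengths add up in the product
$$\lambda w=(v\mu_0w_0)\cdot w_0\cdot(\mu_0v^{-1})\cdot w.$$
It follows that $\IC_{\lambda w}\in\CJ$.

Let $V$ be irreducible with extremal weight $\lambda$. The support of $\CZ_V$ has dimension $l(\lambda)$ and contains the orbit of $\lambda$. So the map defining $\CZ_V\star L$ is finite over the orbit of $\lambda w$, and $\IC_{\lambda w}$ is a constituent of $\CZ_V\star L$.

By Gabber's theorem, the weight filtration on the nearby cycles of a pure perverse sheaf is the monodromy filtration. By (Z3) and our assumption, $\CZ_V\star L$ is therefore pure, and hence semi-simple. So it maps onto $\IC_{\lambda w}$. By adjunction, $L$ embeds into the perverse sheaf $\CZ_{V^*}\star\IC_{\lambda w}\in\CJ$.
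\end{proof}

\begin{prop}\label{Koszul}
There is an object $\CK\in\CJ$ with the following property. If $\CG\in\sD(Z\times\Bun_I)$ satisfies $N_V\star\CG=0$ for all $V$, then $\CG$ is a direct summand of $\CK\star\CG$.
\end{prop}

\begin{proof}
Let $\mathfrak i\subset\CO$ be the ideal of the origin, let $n=\dim\check\fg$, and set $\CK=\CZ(\CO/\mathfrak i^n)$.

We first check that $\CK\in\CJ$. Let $P$ be the Koszul resolution of a module $V'\otimes\CO/\mathfrak i$. The tautological endomorphism of $V\otimes\CO$ acts on $V\otimes P$ by a null-homotopic map. So $N_V$ acts by a null-homotopic map on the complex of perverse sheaves $\CZ_V\star\CZ(P)$. By (Z3), $N_V\star L=0$ for every constituent $L$ of the cohomology of $\CZ(P)$. Lemma \ref{cell} gives $\CZ(P)\in\CJ$, and hence $\CK\in\CJ$.

Now consider the triangulated functor $\mathsf R=\CZ(-)\star\CG$. It annihilates the tautological section $\CO\to\check\fg\otimes\CO$, which factors through the tautological endomorphism of the second factor of $V^*\otimes V\otimes\CO$ for a faithful $V$. Any map $V_1\otimes\CO\to V_2\otimes\CO$ that vanishes at the origin factors through $V_1\otimes\CO\to V_1\otimes\check\fg\otimes\CO$. So $\mathsf R$ annihilates all such maps.

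The module $\mathfrak i^j$ has a linear free resolution with at most $n$ terms. The inclusion $\mathfrak i^{j+1}\to\mathfrak i^j$ lifts to a map of resolutions whose components vanish at the origin. Thus $\mathsf R(\mathfrak i^{j+1})\to\mathsf R(\mathfrak i^j)$ is a map of objects with $n$-step filtrations, which is zero on all subquotients. A composition of $n$ such maps is zero. Hence $\mathsf R(\mathfrak i^n)\to\mathsf R(\CO)=\CG$ is zero, and $\CG\to\CK\star\CG$ is a split injection.
\end{proof}

\ssec{Proof of Theorem \ref{NOS}}

\sssec{}

We show that (1) implies (2). For $K=I^0$ and $K=I$ this is Corollaries \ref{tame} and \ref{unipotent}. Let $\sigma$ be unramified at $x$. By Corollary \ref{unipotent}, it is enough to treat $\CG\in\Av_I(\CF^\sharp)$.

By \eqref{Z on eigen} and Proposition \ref{Koszul}, $\CG$ lies in the thick subcategory generated by objects of the form $\CK_1\star\IC_{w_0}\star\CK_2\star\CG$. Schubert cells lift to $G((t))$, so convolution with an object of $\sD(\Fl)^I$ preserves every collection $\langle\CD\rangle$. The object $\IC_{w_0}\star\CK_2\star\CG$ is $G[[t]]$-equivariant and lies in $\langle\CF\rangle$. We conclude by Sect.~\ref{averages}(c).

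\sssec{}

That (2) implies (3) follows from Sect.~\ref{averages}(a).

Assume (3). In all three cases, Lemma \ref{Mellin}(1) gives a non-zero $(I,\chi)$-equivariant eigen-complex for some $\chi$. By (Z1) and \eqref{Z on eigen},
$$\dim\Psi(V^*_\sigma\otimes V_\sigma)=\dim\Psi(V^*_\sigma)\cdot\dim\Psi(V_\sigma).$$
If $V_\sigma$ had a non-zero part of positive slope, the identity endomorphism of this part would make the left-hand side larger. So $\sigma$ is tame.

If $K=I$, we can take $\chi$ to be trivial, and \eqref{Z on eigen} shows that the monodromy is unipotent. If $K=G[[t]]$, the Hecke functors extend over $x$ and take values in complexes that are locally acyclic over $X$. Then the monodromy is trivial.\qed

\section{The equivalence}

We now adopt the assumptions of Theorem \ref{main}. All eigen-complexes will have the eigenvalue $\sigma|_U$, unless we say that the Hecke property holds over $X$.

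\ssec{The spherical case}

\sssec{}\label{input}

We choose a square root of the canonical bundle, and use it to identify half-twisted D-modules with ordinary ones. We need the following results of \cite{GLC}. For (GL2), see Section 6 of Part I, and Parts III and IV for the cuspidality.

\smallskip

\noindent(GL1) Let $\on{LS}$ be the stack of $\cG$-local systems on $X$. The category $\on{QCoh}(\on{LS})$ acts on the category of all D-modules on $\Bun_G$, and the Hecke functors are given by the tautological bundles. The fiber of this category at $\sigma$, which is the category of Hecke eigen-objects over $X$, is equivalent to the category of complexes of vector spaces.

\smallskip

\noindent(GL2) A suitable shift $\CF_\sigma$ of the generator of this fiber is a holonomic D-module. It is semi-simple and cuspidal.

\smallskip

Our trivialization of $\sigma$ at $x$ gives isomorphisms of eigen-complexes $\CV\star\CF_\sigma\simeq V\otimes\CF_\sigma$. In particular, the functor $\CK\mapsto\CK\star\CF_\sigma$ is t-exact on $\sD(\Gr)^{G[[t]]}$.

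\begin{lem}\label{spherical}\hfill

\smallskip

\noindent{\em(1)} Every constituent of an eigen-complex on $Z\times\Bun_G$ has the form $\CM\boxtimes\CF_0$, where $\CF_0$ is a direct summand of $\CF_\sigma$.

\smallskip

\noindent{\em(2)} The functor $E\mapsto E\otimes\CF_\sigma$ is an equivalence from finite-dimensional vector spaces to perverse eigen-complexes on $\Bun_G$.
\end{lem}

\begin{proof}
(1) Let $\CG$ be an eigen-complex. For a geometric point $\tau:\on{Spec}\kk'\to\on{LS}$, set $\CG_\tau=\tau_*\kk'\otimes\CG$. Over $U$ it has the Hecke property with respect to both $\tau$ and $\sigma$.

Suppose that $\CG_\tau\neq0$. Take sections of one of its cohomology sheaves on an affine chart. We obtain a non-zero $\kk'$-vector space $E$ and horizontal isomorphisms $V_\tau\otimes E\simeq V_\sigma\otimes E$ over $U$, functorial and multiplicative in $V$. They make $\CO_U\otimes E$ a module over the algebra with connection of functions on $\on{Isom}(\tau,\sigma)$.

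This algebra acts through a non-zero quotient $\CO_U\otimes A$ with trivial connection, where $A$ is finitely generated over $\kk'$. A $\kk'$-point of $A$ is a horizontal isomorphism of $\tau$ and $\sigma$ over $U$. It extends to $X$, since neither connection has a pole.

Thus $\CG$ is set-theoretically supported at the closed point $\sigma$ of $\on{LS}$. By (GL1), it is built by colimits and shifts from objects $\CM\boxtimes\CF_\sigma$, where $\CM$ is a D-module on $Z$. As $\CF_\sigma$ is semi-simple, the irreducible subquotients of these objects have the required form.

(2) Let $\CG$ be a perverse eigen-complex. By (1), $\sH_V(\CG)[1]$ is perverse on $X\times\Bun_G$ and has no constituents supported over $x$. So it is the intermediate extension from $U$, and the $\alpha_V$ extend uniquely over $X$. Their iterates over $X^n$ are symmetric, as can be checked on the diagonal. No higher coherence arises for perverse sheaves. Hence (GL1) applies.
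\end{proof}

\ssec{The functor}

\sssec{}

For $\CS\in\sD(\Gr)^K$ consider the functor $\CS\star-:\sD(\Bun_G)\to\sD(\Bun_K)$. We normalize it so that the skyscraper at $1$ gives the t-exact pull-back. Its right adjoint is the $*$-convolution with the dual kernel; cf.\ \cite[Sect.~5.1]{ABBGM}. We denote this adjoint by $\CH(\CS,-)$. It commutes with the Hecke functors over $U$.

The same construction on $\Gr$ gives an object $\CH(\CS,\CS')\in\sD(\Gr)^{G[[t]]}$, such that
$$\Hom(\CS\star\CK,\CS')=\Hom(\CK,\CH(\CS,\CS')).$$
By associativity of convolution, $\CH(\CS,\CS'\star\CG)=\CH(\CS,\CS')\star\CG$, where $\CG$ is either a spherical complex on $\Gr$ or a complex on $\Bun_G$.

Convolution with $\CV$ is exact on $\Perv(\Gr)$; see \cite[Sect.~2.1]{ABBGM}. Hence, for perverse $\CS$ and $\CS'$, the complex $\CH(\CS,\CS')$ lives in degrees $\geq0$. We write $\CH^i(\CS,\CS')$ for its cohomology sheaves, and regard them also as representations of $\cG$.

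\begin{prop}\label{exact}
The functor $\CS\mapsto\CS\star\CF_\sigma$ is t-exact. If $\CS$ is a semi-simple perverse sheaf, then so are $\CS\star\CF_\sigma$ and $\CS\star\CV$.
\end{prop}

\begin{proof}
Let $\CS$ be irreducible. The decomposition theorem and the relative hard Lefschetz theorem hold for projective direct images of arbitrary semi-simple holonomic D-modules \cite{Mo}. So both convolutions are semi-simple complexes, with isomorphic cohomology in degrees $i$ and $-i$. For $n<0$ we have
$$\Hom(\CS\star\CF_\sigma,\CS\star\CF_\sigma[n])=\Hom(\CF_\sigma,\CH(\CS,\CS)\star\CF_\sigma[n])=0.$$
Hence $\CS\star\CF_\sigma$ is perverse.
\end{proof}

\sssec{}

The map $\CR\star\CF_\sigma\simeq\CO(\cG)\otimes\CF_\sigma\to\CF_\sigma$, given by evaluation at $1$, makes $\CF_\sigma$ a left $\CR$-module. For a finitely generated right $\CR$-module $\CM$ we set
$$\Phi(\CM)=\on{coeq}\bigl(\CM\star\CR\star\CF_\sigma\rightrightarrows\CM\star\CF_\sigma\bigr).$$
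This functor is right exact, and $\Phi(\CS\star\CR)=\CS\star\CF_\sigma$. By construction it is compatible with translations and with the change of $K$.

Let us call an irreducible perverse sheaf on $\Bun_K$ {\it old} if it is a direct summand of $\CS\star\CF_\sigma$ for an irreducible $\CS\in\Perv(\Gr)^K$. The functor $\sH_V[1]$ sends old sheaves to perverse sheaves. So it is exact on the perverse sheaves whose constituents are old. It follows that $\Phi$ takes values in $\Eig_\sigma^K$.

\begin{lem}\label{free}
The functor $\Phi$ is fully faithful on free modules.
\end{lem}

\begin{proof}
Write $\CH^0=\CH^0(\CS,\CS')$. We have
$$\Hom_\CR(\CS\star\CR,\CS'\star\CR)=\Hom(\CS,\CS'\star\CR)=(\CH^0\otimes\CO(\cG))^\cG.$$
On the other side, morphisms of eigen-complexes $\CS\star\CF_\sigma\to\CS'\star\CF_\sigma$ are the same as morphisms of eigen-complexes $\CF_\sigma\to\CH^0\star\CF_\sigma$. By Lemma \ref{spherical}(2), they form the vector space underlying $\CH^0$. In these terms $\Phi$ is the evaluation at $1\in\cG$, which is bijective.
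\end{proof}

\ssec{Irreducible objects}

The following proposition is the place where Theorem \ref{NOS} is used.

\begin{prop}\label{old}
All constituents of any $\CF\in\Eig_\sigma^K$ are old. On each connected component of $\Bun_K$, the perverse sheaf $\CF$ has finite length.
\end{prop}

\begin{proof}
Let $\CD$ be the collection of the objects $\CS\star\CF_\sigma$ with $\CS\in\sD(Z\times\Gr)$. Our operations can be performed on $\CS$, so $\CD^\sharp=\CD$. By Lemma \ref{spherical}(1), $\langle\CD\rangle$ contains $\Av_{G[[t]]}(\CF^\sharp)$. By Theorem \ref{NOS}, it contains $\CF$.

Apply $\Av_K$. We find that, over any quasi-compact open substack, $\CF$ lies in the thick subcategory generated by the $\CS\star\CF_\sigma$ with $\CS\in\sD(\Gr)^K$. The first assertion now follows from Proposition \ref{exact}.

For the second, it is enough to show that the stalks of all the $\CS\star\CF_\sigma$ vanish outside one open substack that is quasi-compact on each component. This is the usual consequence of cuspidality; cf.\ \cite{DG}. We may assume that $K=G^k$. Outside such a substack, a bundle has a reduction to a proper parabolic $P$, for which the graded pieces of the nilradical, twisted by $\CO(-kx)$, have no $H^1$. After a translation by $G[[t]]$, the level structure is compatible with the reduction.

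Consider the stack of $P$-bundles with level structure that have the same Levi quotient. It is the classifying stack of a unipotent group. So the stalk is a shift of the $!$-integral of $\CS\star\CF_\sigma$ over this stack. Passing to a deeper level changes the integral only by a shift. We may therefore interchange it with the integral over $\Gr$, and consider a single translate of $\CF_\sigma$. By the Iwasawa decomposition, the translation is by an element of $P((t))$. The integral is then a shift of a stalk of the constant term of $\CF_\sigma$, which is zero.
\end{proof}

\sssec{}\label{receives}

It follows that kernels and cokernels of morphisms in $\Eig_\sigma^K$ inherit the Hecke property. So this category is abelian. The Hecke functors link all connected components, so an eigen-complex that vanishes on one of them is zero. Hence the objects of $\Eig_\sigma^K$ have finite length.

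Let $\CF\in\Eig_\sigma^K$, and let $\CS$ be perverse. By d\'evissage, $\CH(\CS,\CF)$ lives in degrees $\geq0$, and its constituents are summands of $\CF_\sigma$. Its cohomology sheaves are therefore perverse eigen-complexes, and thus multiples of $\CF_\sigma$.

If $\CF\neq0$, it has an irreducible perverse subsheaf, which is old. So $H^0\CH(\CS,\CF)\neq0$ for some irreducible $\CS$. By adjunction, there is a non-zero morphism $\CS\star\CF_\sigma\to\CF$ in $\Eig_\sigma^K$.

\begin{prop}\label{simples}
Finitely generated $\CR$-modules have finite length. The functor $\Phi$ is exact and faithful. Every irreducible object of $\Eig_\sigma^K$ is a direct summand of some $\CS\star\CF_\sigma$.
\end{prop}

\begin{proof}
Let $\CS$ be semi-simple. The algebra $A=\End_\CR(\CS\star\CR)$ is finite-dimensional, by the proof of Lemma \ref{free}. The group $\cG$ acts on it through $\CR$, with $A^\cG=\End(\CS)$. We claim that $A$ is semi-simple. Its radical $J$ is $\cG$-stable. A non-zero subrepresentation of $J$ gives a non-zero map $f:\CS\star\CV\to\CS$ whose components in $A$ lie in $J$. By Proposition \ref{exact}, there is $f':\CS\to\CS\star\CV$ such that $ff'$ is a non-zero idempotent. But $ff'\in J$, a contradiction.

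Let $\CM$ be the summand of $\CS\star\CR$ cut out by a primitive idempotent. A non-zero submodule of $\CM$ receives a non-zero map from $\CS_1\star\CR$ for some irreducible $\CS_1$. By the claim for $\CS\oplus\CS_1$, the composition $\CS_1\star\CR\to\CM$ is a split surjection. So $\CM$ is irreducible. By Lemma \ref{free} and Sect.~\ref{receives}, the same argument shows that $\Phi(\CM)$ is irreducible.

Thus $\CS\star\CR$ and $\CS\star\CF_\sigma$ are semi-simple objects of the same finite length. Together with Sect.~\ref{receives}, this gives the first and the last assertion. It also shows that $\Phi$ sends irreducibles to irreducibles and preserves the length of every free module.

Being right exact, $\Phi$ cannot increase lengths. Writing a module as a quotient of a free one, we see that $\Phi$ preserves all lengths. Hence it is exact and faithful.
\end{proof}

\ssec{Residues}

It remains to compare extensions. An extension of $\CS\star\CF_\sigma$ by $\CS'\star\CF_\sigma$ will give a vector in $\CH^1(\CS,\CS')$. Not all such vectors come from extensions on $\Gr$: there is an obstruction in $\Ext^2$ of the derived Satake category. We now show that the Hecke functors detect this obstruction.

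\sssec{}

Let $E_1$ and $E_2$ be complexes on a stack over $X$, both universally locally acyclic over $X$. Let $i$ and $j$ be the embeddings of the loci over $x$ and over $U$. A morphism $a:j^*E_1\to j^*E_2$ has a {\it residue}
$$\res(a):i^*E_1\to i^*j_*j^*E_2\to i^!E_2[1]\simeq i^*E_2[-1].$$
It vanishes if $a$ extends over $x$. It is compatible with composition with morphisms defined over $X$. It is also compatible with $*$-pull-backs and $!$-direct images, as long as the complexes remain locally acyclic.

Let $\CK\in\sD(\Gr)^{G[[t]]}$ and $V\in\Rep(\cG)$. Consider the local Hecke stack for modifications at $x$ and at a moving point $y\in X$. Let $E_1$ be the convolution obtained by modifying first at $x$ with the kernel $\CK$, and then at $y$ with the kernel $\CV$. Let $E_2$ be the convolution in the opposite order. They send a complex $\CG$ on $\Bun_G$ to $\CK\star\sH_V(\CG)$ and $\sH_V(\CK\star\CG)$, respectively.

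The complexes $E_1$ and $E_2$ are canonically isomorphic over $U$. The residue of this isomorphism is a map, functorial in $\CK$,
$$\res_{\CK,V}:\CK\star\CV\to\CV\star\CK[-1].$$
On cohomology it induces a map of representations
$$r_{\CK,V}:H^1(\CK)\otimes V\to V\otimes H^0(\CK).$$

\begin{lem}\label{residue}
Suppose that $\CK$ lives in degrees $0$ and $1$, and that $r_{\CK,V}=0$ for all $V$. Then the connecting map $\partial:H^1(\CK)\to H^0(\CK)[2]$ is zero.
\end{lem}

\begin{proof}
Let $S^\nu\subset\Gr$ be the semi-infinite orbits. Let $\CT_\nu$ be the $!$-integral over $S^\nu$, shifted so as to be t-exact \cite{MV}. We use the same notation for the relative version over $X$. Note that $\CT_\nu(\CK)$ is a $T$-equivariant complex on a point.

Let $V$ be irreducible with lowest weight $\mu$. Then $S^\mu$ meets the support of $\CV$ in one point. Consider the preimage of $S^{\nu+\mu}$ in the support of each of the two twisted products. It contains the piece on which the modification at $x$ lies in $S^\nu$ and the modification at $y$ is this point. For $E_1$ this piece is open, and for $E_2$ it is closed. We obtain maps of complexes with lisse cohomology near $x$:
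$$\CT_\nu(\CK)\to\CT_{\nu+\mu}(E_1),\qquad\CT_{\nu+\mu}(E_2)\to\CT_\nu(\CK).$$

Over $U$ the two pieces coincide. Their parametrizations by $S^\nu$ differ by the element $(t-t(y))^{\mu}\in T[[t]]$. So the residue of the resulting endomorphism of $\CT_\nu(\CK)$ is, up to a sign, the action of the class $\mu\in H_1(T)$.

On the other hand, this residue factors through $\CT_{\nu+\mu}(\res_{\CK,V})$, so it is zero on cohomology. The lowest weights span $H_1(T)$. For a $T$-equivariant complex on a point in degrees $0$ and $1$, the action of $H_1(T)$ on cohomology is the connecting map, viewed as an element of $H^2(BT)\otimes\Hom(H^1,H^0)$. Thus $\CT_\nu(\partial)=0$ in the $T$-equivariant category, for all $\nu$.

The $T$-equivariant cohomology of a spherical perverse sheaf is free over $H^\bullet(BT)$. By the localization theorem, it is generically the sum of the equivariant cohomologies of the $\CT_\nu$. So $\partial$ induces zero on equivariant cohomology. Equivariant cohomology is faithful on semi-simple spherical complexes, by a theorem of Ginzburg; see \cite[Lemma 13]{BF}. Hence $\partial=0$.
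\end{proof}

\begin{prop}\label{ext}
Every extension $0\to\CS'\star\CF_\sigma\to\CF\to\CS\star\CF_\sigma\to0$ in $\Eig_\sigma^K$ is the image under $\Phi$ of an extension of $\CS\star\CR$ by $\CS'\star\CR$.
\end{prop}

\begin{proof}
Write $\CH=\CH(\CS,\CS')$. By adjunction, the class of the extension is a map
$$c:\CF_\sigma\to\CH\star\CF_\sigma[1].$$
On cohomology it gives a morphism of eigen-complexes $\CF_\sigma\to\CH^1\star\CF_\sigma$, that is, a vector $w\in\CH^1$.

The vector $w$ determines the extension. Indeed, if $w=0$, the unit $\CF_\sigma\to H^0\CH(\CS,\CS\star\CF_\sigma)$ lands in the image of $H^0\CH(\CS,\CF)$. By Lemma \ref{spherical}(2) it lifts to a morphism of eigen-complexes, and this lift splits the extension.

Now consider the following two maps, both defined over all of $X$:
$$\on{id}_{V_\sigma}\boxtimes c:\sH_V(\CF_\sigma)\to\CH\star\sH_V(\CF_\sigma)[1],\qquad\sH_V(c):\sH_V(\CF_\sigma)\to\sH_V(\CH\star\CF_\sigma)[1].$$
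Since the extension is one of eigen-complexes, they agree over $U$ under the isomorphism between $E_1$ and $E_2$. So the composition of the first map with this isomorphism extends over $x$, and its residue is zero. On cohomology this says that $r_{\CH,V}(w\otimes v)=0$ for all $v\in V$.

Let $\CW\subset\CH^1$ be the subrepresentation generated by $w$. Since $r_{\CH,V}$ is equivariant, it vanishes on $\CW\otimes V$. Apply Lemma \ref{residue} to the preimage of $\CW$ in $\tau_{\leq1}\CH$. We find that the inclusion of $\CW$ lifts to a map $\CW\to\CH[1]$. By adjunction, this map is an extension of $\CS\star\CW$ by $\CS'$ in $\Perv(\Gr)^K$.

Convolve this extension with $\CR$, and pull it back along the map $\CS\star\CR\to\CS\star\CW\star\CR$ defined by $w$. The image of the result under $\Phi$ is an extension with the same vector $w$. So it is the given one.
\end{proof}

\ssec{Proof of Theorem \ref{main}}

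\sssec{}

Consider the following property of an object $\CF\in\Eig_\sigma^K$. For every free module $\CN$ and every class in $\Ext^1(\Phi(\CN),\CF)$, there is a surjection $\CN'\to\CN$ from a free module, such that the class vanishes on $\Phi(\CN')$.

By Proposition \ref{ext}, the objects $\CS'\star\CF_\sigma$ have this property. It passes to direct summands and to extensions. By Proposition \ref{simples}, it therefore holds for all $\CF$. We can restate this as follows.

\smallskip

\noindent$(*)$ Let $\CF_1\to\CF_2$ be a surjection in $\Eig_\sigma^K$, and let $\CN$ be free. Any map $\Phi(\CN)\to\CF_2$ lifts to $\CF_1$ after $\CN$ is replaced by a suitable free module surjecting onto it.

\sssec{}

Let us show that $\Phi$ is full. Let $f:\Phi(\CM_1)\to\Phi(\CM_2)$ be a morphism, and choose surjections $\CN_i\to\CM_i$ from free modules. By $(*)$, we may assume that $f$ lifts to a map $\Phi(\CN_1)\to\Phi(\CN_2)$. By Lemma \ref{free}, the lift comes from a map $\CN_1\to\CN_2$. As $\Phi$ is faithful, the latter descends to a map $\CM_1\to\CM_2$, whose image under $\Phi$ is $f$.

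Finally, by $(*)$ and induction on the length, every $\CF\in\Eig_\sigma^K$ is a quotient of $\Phi(\CN)$ for a free $\CN$. The same applies to the kernel. So $\CF$ is the cokernel of a map $\Phi(\CN')\to\Phi(\CN)$. Since $\Phi$ is full and exact, $\CF$ lies in its essential image. Thus $\Phi$ is an equivalence.\qed

\end{document}
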